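\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}

\title{Global nonlinear damping around inhomogeneous stationary states of the Vlasov-HMF model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
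We prove nonlinear Landau damping, for all times, around inhomogeneous stationary states of the Vlasov-HMF model that satisfy the Penrose criterion. The perturbations are even and of Gevrey regularity. If the data are supported where the frequency of the pendulum exceeds two thirds of its value at the center, the magnetization converges at the sharp rate $t^{-3}$ of the linear theory and the solution scatters. If the data are constant near the center, any compact support inside the separatrix is allowed. We also show that some restriction of this kind is necessary: the linear estimate fails for suitable perturbations reaching the orbit of half the central frequency.
\end{abstract}

\maketitle

\section{Introduction}

We consider the attractive Vlasov-HMF equation for distributions that are even, meaning $f(t,-x,-v)=f(t,x,v)$. This symmetry is propagated, and the equation becomes
\begin{equation}\label{HMF}
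\partial_tf+\Big\{f,\frac{v^2}2-M(t)\cos x\Big\}=0,\qquad M(t)=\int_{\T\times\R}f(t,x,v)\cos x\dd x\dd v .
\end{equation}
Here $\T=\R/2\pi\mathbb Z$ carries its normalized measure and $\{f,g\}=\partial_xf\partial_vg-\partial_vf\partial_xg$. Smooth compactly supported data give a unique global solution. We are interested in the inhomogeneous stationary states
\[
\eta=G(h_0),\qquad h_0=\frac{v^2}2-M_0\cos x,\qquad M_0=\int\eta\cos x\dd x\dd v>0 .
\]

Near homogeneous states, nonlinear Landau damping is known for general Vlasov equations in Gevrey classes \cite{MV,BMM,GNR}, and for the HMF model in Sobolev spaces \cite{FR}. Near inhomogeneous states the particles follow a pendulum, and its elliptic point limits the damping to an algebraic rate. The tail $t^{-3}e^{\pm2i\sqrt{M_0}t}$ of the magnetization was identified by Barr\'e, Olivetti and Yamaguchi \cite{BOY}. Faou, Horsin and Rousset \cite{FHR} proved damping and scattering for the linearized equation under a Penrose criterion. For even data their Theorem 2.4 gives the rate $t^{-3}$, and they left the nonlinear problem open. Bian, Grenier, Huang and Pausader \cite{BGHP} have since treated the odd part of the linear problem, in which translation invariance rules out a Penrose condition. Linear damping with trapped particles in the gravitational Vlasov-Poisson system is studied in \cite{HRSS}.

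The closest nonlinear result is due to Faou, Rousset and Seetohul \cite{FRS}. They consider states that are compactly supported inside the separatrix and constant near the center, and even Sobolev perturbations of size $\eps$ that vanish near the center. They prove damping up to times of order $1/\eps$, and remark that it is unclear whether analyticity would give more. A comparable finite time result in a Kepler potential is proved in \cite{CL}.

We obtain results for all times. Theorem \ref{main} is a nonlinear version of the damping theorem of \cite{FHR}, with the elliptic point included and with the leading term of the asymptotics. Theorem \ref{flat} removes the time restriction in the geometric setting of \cite{FRS}, for Gevrey data. Theorem \ref{fail} shows that the unrestricted extension of the linear estimate is false.

Let us describe the mechanism when $M_0=1$. Suppose that $M$ has a component of frequency $j\omega$ at time $s$, where $\omega$ is the frequency of some orbit. For even integers $0<\ell<j$, it produces an echo of frequency $\ell\omega$ at time $t=js/\ell$, amplified by a factor $\eps t$. Each echo thus lowers the frequency by at least $2\omega_*$, where $\omega_*$ is a lower bound for $\omega$ on the support. We measure $M$ in the complex region $|\im t|<\kappa\log(1+\re t)$. On its boundary, this drop in frequency gains $t^{-2\omega_*\kappa}$, which beats the echo if $2\omega_*\kappa>1$. On the other hand, the center produces the terms $t^{-3}e^{\pm2it}$, $t^{-5}e^{\pm4it}$, and so on, while the characteristics require a field that is $o(t^{-2})$. The first term can be removed by a normal form. The second forces $\kappa<3/4$. The two conditions are compatible exactly when $\omega_*>2/3$.

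Several tools are borrowed. Absorbing echoes by a loss of regularity that grows with time is the idea of \cite{MV,BMM,GNR}. Rotating the frequencies to reach complex times is a form of complex scaling \cite{AC}. We use sequences of holomorphic approximations as in KAM theory \cite{Z}. The linear part goes through a Volterra equation as in \cite{FHR}, and the magnetization is modulated as in \cite{FRS}.

\section{Statements of the main results}

\subsection{Action-angle variables}

For $\lambda>0$, the function $f^\lambda(t,x,v)=\lambda^{-1}f(t/\lambda,x,\lambda v)$ solves \eqref{HMF} with magnetization $\lambda^{-2}M(t/\lambda)$. We may therefore assume $M_0=1$, and we do so throughout. We write $c=\cos x$, and $\psi_t$ for the flow of $h_0$.

We use the following classical facts \cite[Section 7]{FHR}. In the eye $\{h_0<1\}$ there are action-angle variables $(\theta,a)$ in which $h_0=H(a)$ and $\psi_t(\theta,a)=(\theta+t\omega(a),a)$. With $\mathbf K$ the complete elliptic integral,
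\[
\omega=H'=\frac{\pi}{2\mathbf K\big(\sqrt{(1+h_0)/2}\big)},\qquad \omega'<0,\qquad \omega(a)=1-\frac a8+O(a^2).
\]
The coordinates $z=\sqrt{2a}(\cos\theta,-\sin\theta)$ are analytic, symplectic and odd in the whole eye, center included \cite{SM}. We write $g_\ell(a)$ for the Fourier coefficients in $\theta$ of a function $g$. Those of $c$ are denoted by $C_\ell=C_{-\ell}$. They are real, vanish for odd $\ell$, do not vanish for even $\ell\ne0$ and $a>0$, and $C_2=-a/4+O(a^2)$.

An even holomorphic function of $z$ is a holomorphic function of $(\theta,a)$, also across $a=0$. For complex values we have $|z|^2\simeq|a|e^{2|\im\theta|}$.

The kernel and the dispersion function of the linearized equation are
\begin{equation}\label{KD}
\begin{gathered}
K(t)=\int\{\eta,c\}\,c\circ\psi_t=\sum_\ell i\ell\int\eta'(a)C_\ell^2e^{i\ell\omega t}\dd a,\\
D(\xi)=1-\hat K(\xi)=1+\sum_{\ell\ne0}\int\frac{\ell\,\eta'(a)C_\ell^2}{\ell\omega-\xi}\dd a,
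\end{gathered}
\end{equation}
where $\hat K(\xi)=\int_0^\infty K(t)e^{-i\xi t}\dd t$. The Penrose criterion of \cite{FHR} for the cosine component is
\begin{equation}\label{pen}
D(\xi)\ne0\quad\text{for }\im\xi\le0 .
\end{equation}

\subsection{Nonlinear damping}

We use the Gevrey norms $\|f\|_{\gamma,\rho}=\sup_\alpha\rho^{|\alpha|}|\alpha|!^{-\gamma}\|\partial^\alpha_{x,v}f\|_{L^\infty}$. Let $E_{2/3}\approx0.68$ and $E_{1/2}\approx0.94$ be the energies at which $\omega=2/3$ and $\omega=1/2$. The center has energy $-1$ and the separatrix has energy $1$.

\begin{theorem}[Nonlinear damping]\label{main}
For each $E\in(-1,E_{2/3})$ there exist $\gamma_0>1$ and $\mu>0$ with the following property. Let $1<\gamma\le\gamma_0$ and $\rho>0$. Let $\eta$ be a stationary state supported in $\{h_0\le E\}$, satisfying $\|\eta\|_{\gamma,\rho}<\infty$ and \eqref{pen}. Then there are $\eps_0,\delta,C>0$ such that, if $r^0$ is even, supported in $\{h_0\le E\}$, and $\eps=\|r^0\|_{\gamma,\rho}\le\eps_0$, the solution of \eqref{HMF} with datum $\eta+r^0$ satisfies
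\[
\Big|M(t)-M_\infty-\frac{\re\big(b\,e^{2i\sqrt{M_\infty}\,t}\big)}{(1+t)^3}\Big|\le\frac{C\eps}{\jb t^{3+\mu}}\qquad\text{for all }t\ge0,
\]
for some $M_\infty>0$ and $b\in\mathbb C$. Moreover,
\[
|M_\infty-1-\mathfrak a(r^0)|+|b-\mathfrak b(r^0)|\le C\eps^{1+\delta},
\]
where $\mathfrak a$ and $\mathfrak b$ are bounded real-linear functionals and $\mathfrak b\not\equiv0$.
\end{theorem}

In particular, the rate $t^{-3}$ is sharp. We do not assume that $G$ is monotone, and $r^0$ need not satisfy any orthogonality or flatness condition.

\begin{theorem}[Data that are constant near the center]\label{flat}
For $-1<E'<E<1$ and $N\ge3$ there exists $\gamma_0>1$ with the following property. Let $\gamma,\rho,\eta,r^0$ be as in Theorem \ref{main} for this value of $E$, and assume that $\eta$ and $r^0$ are constant on $\{h_0\le E'\}$. If $\eps$ is small enough, there is $M_\infty=1+O(\eps)$ such that $|M(t)-M_\infty|\le C\eps\jb t^{-N}$ for all $t\ge0$.
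\end{theorem}

\begin{corollary}[Scattering]\label{scat}
In both theorems, let $\psi_t^\infty$ be the flow of $v^2/2-M_\infty\cos x$. There is a continuous function $g_\infty$ such that
\[
\|f(t)\circ\psi_t^\infty-g_\infty\|_{L^\infty}\le C\eps\jb t^{-1}.
\]
Furthermore, $f(t)$ converges weakly to a stationary state with magnetization $M_\infty$.
\end{corollary}

\subsection{About the assumptions}

The linear estimate of \cite{FHR} requires no condition on the support. Its nonlinear counterpart does.

\begin{theorem}[Failure of the linear estimate]\label{fail}
Let $\eta$ be as in Theorem \ref{main}, and let $E_{1/2}<E''<1$. There is an even $r^0$ of Gevrey class $\gamma$, supported in $\{h_0\le E''\}$, such that the magnetizations $M_\eps$ of the solutions with data $\eta+\eps r^0$ satisfy
\[
\lim_{\eps\to0}\ \inf_{\bar M\in\R}\ \sup_{t\ge0}\ \eps^{-1}\jb t^3|M_\eps(t)-\bar M|=+\infty .
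\]
\end{theorem}

\begin{proposition}\label{ex}
For all $\gamma>1$ and $E>-1$, there is a nonincreasing $G\ge0$ with $G'(-1)<0$ such that $\eta=G(h_0)$ is a stationary state of Gevrey class $\gamma$, supported in $\{h_0\le E\}$ and satisfying \eqref{pen}. There also exist states satisfying the assumptions of Theorem \ref{flat}.
\end{proposition}

Several questions remain open. We do not treat perturbations that are not even, data that meet the separatrix, or Gevrey indices far from $1$. For data that are not flat at the center, we do not decide the range $E_{2/3}\le E\le E_{1/2}$. Finally, Theorem \ref{fail} disproves the uniform estimate but does not exclude a slower damping.

\subsection{Organization}

Section \ref{S3} deduces Theorem \ref{main} from two propositions on the pendulum with a prescribed magnetization. Section \ref{S4} studies the characteristics and proves Corollary \ref{scat}. Theorem \ref{fail} is proved in Section \ref{S5}, and Proposition \ref{ex} in Section \ref{S6}. Section \ref{S7} contains the analysis in complex time. It proves the two propositions and Theorem \ref{flat}.

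\section{Proof of the damping Theorem \ref{main}}\label{S3}

\subsection{Families of holomorphic functions}

Fix actions $a_1<a_2$ and a number $\omega_*$ such that $\{h_0\le E\}\subset\{a<a_1\}$ and $\omega(a_2)>\omega_*>2/3$. Choose
\[
\frac1{2\omega_*}<\kappa<\frac34,\qquad \mu=\frac1{20}\min(3-4\kappa,\,2\omega_*\kappa-1),\qquad \gamma_0=1+\frac\sigma{10},
\]
where $\sigma>0$ is sufficiently small in terms of $\kappa$ and $\mu$. The symbol $\delta_0$ stands for small positive constants independent of $\eps$ and of the time scale. For complex times $t,s$ we write $y=|\im t|$ and $y_s=|\im s|$. We set
\[
w(t)=\jb t^{-3-\mu}e^{y/\kappa},\qquad e_\pm(t)=(1+t)^{-3}e^{\pm2it}.
\]
For $T$ a power of $2$, consider the convex domain
\[
\Omega_T=\big\{0<\re t<T,\ \ y<\kappa\log(1+\re t),\ \ y<T^{-1+5\sigma}\re t\big\}.
\]
On $\Omega_T$ we have
\begin{equation}\label{wts}
w\le C\jb t^{-2-\mu},\qquad w\le C\jb t^{-3}e^{2y},\qquad \jb t^{-4}e^{2y}+\jb t^{-5}e^{4y}\le C\jb t^{-3\mu}w .
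\end{equation}

Given a large power of two $T_1$, a \emph{family} is a sequence $m=(m_T)_{T\ge T_1}$ of bounded holomorphic functions on the domains $\Omega_T$, real on the real axis, such that
\[
[m]:=\sup_T\sup_{\Omega_T\cap\Omega_{2T}}\frac{|m_{2T}-m_T|}{\mathcal E_T}<\infty,\qquad \mathcal E_T(t)=\exp(-T^5+T^3\re t).
\]
A family converges on $(0,\infty)$, and we also denote its limit by $m$. The space $\cX$ consists of the families of the form
\[
m_T=m^\flat+m_T^\sharp,\qquad m^\flat=\beta e_++\bar\beta e_-,\qquad \|m\|:=[m]+|\beta|+\sup_T\sup_{\Omega_T}\frac{|m_T^\sharp|}{w}<\infty .
\]
We call $\beta$ the tail coefficient of $m$.

For a real function $m$, let $\cM[f^0,m](t)=\int f(t)c$, where $f$ solves the linear transport equation
\begin{equation}\label{tr}
\partial_tf+\{f,h_0-m(t)c\}=0,\qquad f(0)=f^0 .
\end{equation}
Put $\fc(\phi)=\int\phi_0C_0\dd a$ and $\cS\phi=\cM[\phi,0]-\fc(\phi)$. Then $K=\cS\{\eta,c\}$. In the next two statements, which are proved in Section \ref{S7}, all data are even and supported in $\{a\le a_1\}$.

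\begin{proposition}\label{free}
The function $\cS\phi$ is the limit of a family in $\cX$, with
\[
\|\cS\phi\|\le C\|\phi\|_{\gamma,\rho},\qquad |(\cS\phi)_T^\sharp|\le C\|\phi\|_{\gamma,\rho}\jb t^{-\mu}w .
\]
The family and the constant do not depend on $T_1$.
\end{proposition}

\begin{proposition}\label{nonlin}
There is $\delta>0$ such that, for small $\eps$, the following holds with some $T_1=T_1(\eps)$ that tends to infinity as $\eps\to0$. If $\|r\|_{\gamma,\rho}\le\eps$ and $\|m\|\le\eps$, then on $(0,\infty)$
\[
\cM[\eta+r,m]=1+\fc(r)+\cS r+K*m+q+Q,
\]
where $q\in\R$, $Q\in\cX$ and $|q|+\|Q\|\le C\eps^{1+\delta}$.
\end{proposition}

\subsection{The Volterra equation}

We convolve families level by level, along the segment $[0,t]$. We also set
\[
K\star n(t)=\int_0^{t/2}K_T(s)n_T(t-s)\dd s .
\]
Let $k_+$ be the tail coefficient of $K$, and $k_-=\bar k_+$.

\begin{lemma}\label{conv}
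If $[n]\le1$ and $|n_T|\le\jb t^{-5/2}e^{2y}$, then
\[
K*n-K\star n=\sum_\pm k_\pm\hat n(\pm2)e_\pm+O(\jb t^{-\mu}w).
\]
Moreover, $K\star e_\pm=\hat K(\pm2)e_\pm+O(\jb t^{-\mu}w)$.
\end{lemma}

\begin{proof}
For $y_s\le y/2$ we have $|e_\pm(t)e^{\mp2is}|e^{2y_s}\le C\jb t^{-3}e^{2y}$. On $[0,t/2]$ we also have $e_\pm(t-s)=e_\pm(t)e^{\mp2is}(1+O(|s|/\jb t))$. After this replacement, move the path to the real axis followed by a vertical segment. This gives
\[
\int_0^{t/2}e_\pm(t-s)n_T(s)\dd s=\hat n(\pm2)e_\pm(t)+O(\jb t^{-4}e^{2y}).
\]
Taking $n=K$ and using \eqref{wts} proves the second claim. For the first claim, it remains to note that
\[
|K_T^\sharp(t-s)n_T(s)|\le C\jb t^{-\mu}w(t)\jb s^{-5/2}e^{(2-1/\kappa)y_s},
\]
and that $e^{(2-1/\kappa)y_s}\le C\jb s^{1/2}$.
\end{proof}

We use the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}: if $K\in L^1(\R_+)$ satisfies \eqref{pen}, then $(1-K*)^{-1}=1+R*$ for some $R\in L^1(\R_+)$.

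\begin{proposition}\label{inv}
If $T_1$ is large and $F\in\cX$, the solution of $n=F+K*n$ satisfies $\|n\|\le C\|F\|$. The tail coefficients are related by $D(2)\beta_n=\beta_F+k_+\hat n(2)$.
\end{proposition}

\begin{proof}
Let $\|F\|=1$. Picard iteration gives a bounded holomorphic solution $n_T$ on each $\Omega_T$. Consider a ray $t=e^{i\alpha}\tau$ and the weight $W=\jb t^{-5/2}e^{2y}$. The function $v=n_T/W$ solves
\[
v(\tau)=\frac{F_T}W+\int_0^\tau k(\tau,\tau')v(\tau-\tau')\dd\tau',\qquad
k=e^{i\alpha}K_T(e^{i\alpha}\tau')\frac{W(e^{i\alpha}(\tau-\tau'))}{W(e^{i\alpha}\tau)} .
\]
Here $|k|\le C\jb{\tau'}^{-3}\jb\tau^{5/2}\jb{\tau-\tau'}^{-5/2}$. Since $[K]<\infty$ and $|\alpha|\le T^{-1+5\sigma}$, we have $K_T(e^{i\alpha}\tau')\to K(\tau')$ for each $\tau'>0$ as $T\to\infty$. Consequently,
\[
\int_0^\tau|k(\tau,\tau')-K(\tau')|\dd\tau'\le\frac1{2(1+\|R\|_{L^1})}
\]
for $\tau\ge\tau_0$ and $T\ge T_1$, if $\tau_0$ and $T_1$ are large. On $[0,\tau_0]$, Gronwall's lemma bounds $v$. Applying $1+R*$ then gives $\sup|v|\le C$.

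In particular $n_T$ is integrable along the rays, uniformly in $T$. Subtracting the equations at levels $T$ and $2T$, we get
\[
|n_{2T}-n_T|(t)\le C\mathcal E_T(t)+C\int_0^t|n_{2T}-n_T|\,|\mathrm ds|,
\]
whence $[n]\le C$.

Define $\beta_n$ by the formula of the statement. By Lemma \ref{conv}, $n^\sharp-K\star n^\sharp=O(w)$. We now repeat the first argument with $W=w$. The kernel is restricted to $\tau'\le\tau/2$ and is bounded by $C\jb{\tau'}^{-5/2}$, so we obtain $|n_T^\sharp|\le Cw$.
\end{proof}

\subsection{The fixed point}

Let $\dot\eta=\partial_\lambda\eta^\lambda|_{\lambda=1}=-\eta+2(h_0+c)G'(h_0)$. The scaling of the magnetization gives $\int\dot\eta\,c=-2$. By \eqref{KD} and Parseval's identity, $D(0)=1+\int G'(h_0)(c^2-C_0^2)$. Hence
\begin{equation}\label{mod}
\fc(\dot\eta)=-2-\int\dot\eta\,(c-C_0)=-2D(0)\ne0 .
\end{equation}
Put $r_\lambda=(\eta+r^0)^\lambda-\eta$. For $\lambda-1=O(\eps)$ we have $r_\lambda=r^0+(\lambda-1)\dot\eta+O(\eps^2)$, in a Gevrey norm with a smaller $\rho$.

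Let $\mathcal K$ be the set of pairs $(\lambda,m)$ such that $|\lambda-1|\le L_1\eps$ and $m$ is the limit of a family of norm at most $L_2\eps$. We apply Proposition \ref{nonlin} to $(r_\lambda,m)$, with a fixed multiple of $\eps$ in place of $\eps$, and define
\[
\lambda'=\lambda+\frac{\fc(r_\lambda)+q}{2D(0)},\qquad m'=(1-K*)^{-1}(\cS r_\lambda+Q).
\]
By \eqref{mod} and Propositions \ref{free} and \ref{inv},
\[
\lambda'=1+\frac{\fc(r^0)}{2D(0)}+O(\eps^{1+\delta}),\qquad \|m'\|\le C(1+L_1)\eps+O(\eps^{1+\delta}).
\]
Choosing $L_1$, then $L_2$, then $\eps_0$, we obtain a map from $\mathcal K$ to itself.

The set $\mathcal K$ is convex. By Montel's theorem and dominated convergence, it is compact in $\R\times L^1(\R_+)$. For each $t$, the number $\cM[\eta+r_\lambda,m](t)$ is continuous on $\mathcal K$, and it converges uniformly on $\mathcal K$ as $t\to\infty$. Thus $q$ and $Q\in L^1$ are continuous, and so is our map. Schauder's theorem provides a fixed point, at which $\cM[\eta+r_\lambda,m]=1+m$.

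By uniqueness for \eqref{HMF}, we get $M(t)=\lambda^2(1+m(\lambda t))$. This proves the estimates of the theorem with $M_\infty=\lambda^2$ and $\mathfrak a(r^0)=\fc(r^0)/D(0)$. The number $\mathfrak b(r^0)$ is twice the tail coefficient of $(1-K*)^{-1}\cS\big(r^0+\frac12\mathfrak a(r^0)\dot\eta\big)$.

To see that $\mathfrak b\not\equiv0$, take $r^0=a\,\varphi(a/d)\cos2\theta$, where $\varphi$ is a Gevrey cutoff equal to $1$ near $0$. Then $\fc(r^0)=0$. The tail coefficient of $\cS r^0$ is nonzero and independent of $d$, while $\|\cS r^0\|_{L^1}=O(d^2)$. The formula of Proposition \ref{inv} gives $\mathfrak b(r^0)\ne0$ for small $d$. \qed

\section{Characteristics and proof of the scattering Corollary \ref{scat}}\label{S4}

Let $\Phi_s$ be the backward flow, from time $s$ to time $0$, of the Hamiltonian $-m(s')\,c\circ\psi_{s'}$. The solution of \eqref{tr} satisfies $f(s)\circ\psi_s=f^0\circ\Phi_s$. In the next lemma, $a_2$ may be any action inside the eye.

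\begin{lemma}\label{real}
Let $m$ be real with $|m(s)|\le C\eps\jb s^{-3}$, and let $\eps$ be small. Consider the points within distance $\delta_0$ of $\{0\le a\le a_2\}$ such that $|\im a|\le\delta_0/\jb s$. On this set $\Phi_s$ is holomorphic, and
\[
|\Phi_s-\mathrm{id}|\le C\eps,\qquad |D^j(\Phi_s-\mathrm{id})|\le C_j\eps\jb s^{j-1+\sigma}\quad(j\ge1).
\]
This holds both in the coordinates $z$ and in the coordinates $(\theta,a)$. Moreover, $|\Phi_s(z)|\le2|z|$.
\end{lemma}

\begin{proof}
As long as $\jb{s'}|\im a|$ is small, $c\circ\psi_{s'}$ is holomorphic. Its derivatives of order $j$ are $O(\jb{s'}^j)$, its $\theta$-derivative is $O(1)$, and its $z$-gradient is $O(\jb{s'}|z|)$. Between the times $s$ and $s'\le s$, the action thus moves by $O(\eps\jb{s'}^{-2})$ and the point moves by $O(\eps)$. This propagates the condition on $\im a$ and gives the bounds on $\Phi_s$. Gronwall's lemma gives $|D\Phi_s-I|\le(2+s)^{C\eps}-1$. Cauchy's estimates on balls of radius $\delta_0/\jb s$ give the remaining bounds.
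\end{proof}

Let $\cU$ be a small complex neighborhood of $\T\times[0,a_2]$ in the variables $(\theta,a)$, on which $\re\omega>\omega_*$. We write $\|\cdot\|_\cU$ for the supremum norm on $\cU$, and we allow $\cU$ to shrink finitely many times.

\begin{lemma}[Removal of the tail]\label{nf}
Let $\|m\|\le\eps$. For $t\in\Omega_T$ there are holomorphic symplectic maps $\Psi_t=\mathrm{id}+O(\eps\jb t^{-3}e^{2y})$ on $\cU$ that transform the Hamiltonian $H-m_T(t)c$ into $H+P(t)$, where
\[
\|P(t)+m_T^\sharp(t)c\|_\cU\le C\eps\jb t^{-\mu}w(t),\qquad \|P(t)\|_\cU\le C\eps w(t).
\]
For real $t$, the same holds with $m$ in place of $m_T$.
\end{lemma}

\begin{proof}
Set
\[
\mathcal G(t)=\beta e_+(t)\mathcal G_++\bar\beta e_-(t)\mathcal G_-,\qquad \mathcal G_\pm=i\sum_\ell\frac{C_\ell e^{i\ell\theta}}{\ell\omega\pm2}.
\]
Since $\omega_*>1/2$, the only divisor that vanishes is $2(\omega-1)$. Its simple zero at $a=0$ is cancelled by $C_2$, so $\mathcal G_\pm$ is holomorphic on $\cU$. We have
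\[
(\partial_t+\omega\partial_\theta)\mathcal G=-m^\flat c+O(\eps\jb t^{-4}e^{2y}).
\]
Let $\Psi_t$ be the time one flow of $\mathcal G(t)$. The new Hamiltonian is $H-m_Tc-(\partial_t+\omega\partial_\theta)\mathcal G+O(\eps^2\jb t^{-6}e^{4y})$, and we conclude by \eqref{wts}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
Rescale so that $M_\infty=1$. In the case of Theorem \ref{flat}, take $\Psi_t=\mathrm{id}$ and $P=-mc$. We have
\[
\Phi_t=\Psi_0\circ\tilde\Phi_t\circ(\psi_{-t}\circ\Psi_t^{-1}\circ\psi_t),
\]
where $\tilde\Phi_t$ is the backward flow of $P(s)\circ\psi_s$. The last factor is $\mathrm{id}+O(\eps\jb t^{-2})$. The gradient and the Hessian of $P(s)\circ\psi_s$ are $O(\eps\jb s^{-2-\mu})$ and $O(\eps\jb s^{-1-\mu})$. Hence $D\tilde\Phi_t$ is bounded, and $\tilde\Phi_t$ converges uniformly at the rate $\eps\jb t^{-1-\mu}$. The datum is smooth and even, hence Lipschitz in $(\theta,a)$, so the first claim follows. By the Riemann--Lebesgue lemma, $f(t)$ converges weakly to the $\theta$-average of $g_\infty$. This average has magnetization $\lim M(t)$, and is therefore stationary.
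\end{proof}

\section{Echoes of the tail: proof of Theorem \ref{fail}}\label{S5}

Take $r^0=A(a)\cos2\theta$, where $A$ is the sum of two terms. The first is the function $a\varphi(a/d)$ used at the end of Section \ref{S3}. The second is a small Gevrey bump supported close to the orbit $\omega=1/2$, and nonzero on it. Then $\fc(r^0)=0$, and $\omega>1/3$ on the support.

Integration by parts in $a$ gives $\cS r^0=\beta_0e_++\bar\beta_0e_-+O(\jb t^{-4})$. Let $m_1=(1-K*)^{-1}\cS r^0$, and define $\beta_1$ by $D(2)\beta_1=\beta_0+k_+\hat m_1(2)$. If the bump is small enough, then $\beta_1\ne0$.

Suppose that the theorem fails along a sequence $\eps\to0$. We extract subsequences freely. The corresponding $\bar M$ is $1+O(\eps)$, and we rescale it to $1$. Then $m=M-1$ satisfies $|m|\le C\eps\jb t^{-3}$. The data become $\eta+\eps r_\eps$, with $r_\eps\to r^0+\lambda_1\dot\eta$ in $C^\infty$ for some real $\lambda_1$.

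Write $f(s)\circ\psi_s=\eta+\eps g^1(s)$ and $c_s=c\circ\psi_s$. Duhamel's formula reads
\begin{equation}\label{duh}
m=\eps\cM[r_\eps,0]+K*m+\mathcal Q,\qquad \mathcal Q(t)=\eps\int_0^tm(s)\int g^1(s)\{c_s,c_t\}\dd s .
\end{equation}
The limit of $m/\eps$ solves the linearized equation and decays. This forces $\fc(r^0+\lambda_1\dot\eta)=0$. Hence $\lambda_1=0$ by \eqref{mod}, and $m/\eps\to m_1$.

Lemma \ref{real} gives, in the coordinates $(\theta,a)$,
\[
|g^1|\le C,\qquad |D^ng^1|\le C_n\jb s^{n-1+\sigma}\quad(n\ge1),\qquad |\partial_sg^1|\le C\jb s^{-2+\sigma}.
\]
By interpolation on dyadic time intervals, $g^1(s)$ is bounded in $C^{3/4}$ and converges there as $s\to\infty$, uniformly in $\eps$. So there is a function $\bar g$ such that $g^1(s)\to\bar g$ in $C^{2/3}$ as $\eps\to0$ and $s\to\infty$. Outside the support of $\eta$ we have $\bar g=r^0$.

For each rational $\nu>0$, let $\fm_\nu(\tau)$ be the local weak-$*$ limit on $(0,\infty)$ of $\eps^{-4}m(\tau/\eps)e^{-i\nu\tau/\eps}$. Then
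\begin{equation}\label{apr}
|\fm_\nu(\tau)|\le C\tau^{-3}.
\end{equation}
We claim that
\begin{equation}\label{hier}
D(\nu)\fm_\nu(\tau)=\frac{D(2)\beta_1}{\tau^3}\mathbf 1_{\nu=2}-2\pi\tau\sum_{0<\ell<j}\frac{\ell(j-\ell)}j\,(\bar g_{j-\ell}C_jC_\ell)\big|_{\omega=\nu/\ell}\ \fm_{j\nu/\ell}\Big(\frac{\ell\tau}j\Big),
\end{equation}
where $j$ and $\ell$ are even, and a term is zero if $\nu/\ell$ is not a frequency of the support.

To prove this, integrate \eqref{duh} against $\eps^{-3}e^{-i\nu t}\varphi(\eps t)$, with $\varphi\in C_c^\infty(0,\infty)$. Split $K*m$ at $t/2$, as in Lemma \ref{conv}. The linear terms then give the left side of \eqref{hier} and the first term on its right. In $\mathcal Q$, we expand $c_t$ in modes $\ell$ and split the $s$-integral at $d'/\eps$, with $d'$ small.

For $s\le d'/\eps$, the mode $\ell=0$ contributes $O(\eps^\infty)$. A mode $\ell\ne0$ contributes
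\[
\eps^{-2}\int_0^{d'/\eps}m(s)\int B_\ell(s,a)\,\eps^{-1}\hat\varphi\Big(\frac{\nu-\ell\omega}\eps\Big)\dd a\dd s,\qquad B_\ell=C_\ell\{g^1,c_s\}_{-\ell}.
\]
The function $B_\ell$ vanishes to second order at $a=0$. Its extension by zero has $C^{1,1}$ norm at most $Ce^{-\delta_0|\ell|}\jb s^3$. All the moments of $\hat\varphi$ vanish, so the inner integral is $O(\eps^2e^{-\delta_0|\ell|}\jb s^3)$. The total contribution is $O(d')$.

For $s\ge d'/\eps$ we use
\[
\{c_s,c_t\}=\sum_{j,\ell}e^{i(\ell-j)\theta}e^{i\omega(\ell t-js)}\big[j\ell\omega'(t-s)C_jC_\ell-ijC_jC_\ell'-i\ell C_j'C_\ell\big].
\]
Let $\ell\ne0$. The amplitudes obtained after multiplying by $g^1_{j-\ell}$ vanish at $a=0$. Extended by zero, they converge in $C^{2/3}$ as functions of $\omega$, so their Fourier transforms converge in $L^1$. We integrate in $t$ first, using the variable $\ell t-js$. Fourier inversion gives
\[
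-2\pi j\,(\bar g_{j-\ell}C_jC_\ell)\big|_{\omega=\nu/\ell}\ e^{-ij\nu s/\ell}\Big(\frac{js}\ell-s\Big)_+\varphi\Big(\frac{\eps js}\ell\Big)+o(1/\eps),
\]
uniformly in $s$ and summably in $j,\ell$. For $\ell=0$, the $t$-integral is $O(1)$. Multiplying by $\eps^{-2}m(s)$, integrating in $s$, and letting $\eps\to0$ and then $d'\to0$, we obtain \eqref{hier}.

Fix $\tau_0$, and let $u(\nu)$ be the supremum of $\tau^3|\fm_{\nu'}(\tau)|$ over $\nu'\ge\nu$ and $\tau\le\tau_0$. The nonzero terms of \eqref{hier} have $\ell\ge\nu$ and $j\nu/\ell\ge\nu+2/3$. For $\nu>2$ we deduce
\[
u(\nu)\le C\tau_0e^{-\delta_0\nu}u(\nu+2/3).
\]
Iterating and using \eqref{apr} gives $u(\nu)=0$. Then \eqref{hier} yields $\fm_2=\beta_1\tau^{-3}$. For $\nu=1$, only the term $(\ell,j)=(2,4)$ remains, so that
\[
D(1)\fm_1(\tau)=-16\pi\beta_1\,(r^0_2C_4C_2)\big|_{\omega=1/2}\ \tau^{-2}.
\]
The coefficient is nonzero. This contradicts \eqref{apr} as $\tau\to\infty$. \qed

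\section{Examples of stable stationary states}\label{S6}

We prove Proposition \ref{ex}. Choose $n$ with $1+1/n\le\gamma$. Let $\varphi(p)$ be the multiple of $\exp(-L(1-p)^{-n})$ on $[0,1)$ that has integral $1$, extended by $0$ for $p\ge1$. The probability measure $p|\varphi'(p)|\dd p$ concentrates at $0$ as $L\to\infty$. We may thus fix $L$ so that
\begin{equation}\label{edge}
\int_0^1\frac{p^2|\varphi'(p)|}{1-p}\dd p<2 .
\end{equation}
Set $\eta=A_d\,d^{-1}\varphi(a/d)$, where $A_d=1+O(d)$ is chosen so that $\int\eta\,c=1$. This is a stationary state of Gevrey class $\gamma$, whose support shrinks to the center as $d\to0$.

By symmetry it suffices to consider $\re\xi\ge0$. In \eqref{KD} we use the variables $p=8(1-\omega)/d$ and $\zeta=4(2-\xi)/d$. The Cauchy integral of a compactly supported density is bounded, up to the real axis, by the Lipschitz norm of the density. Since $|C_\ell|\le(Cd)^{|\ell|/2}$, the terms with $\ell\ne2$ sum to $O(d)$. The density of the term $\ell=2$ converges in Lipschitz norm. Therefore, uniformly for $\im\xi\le0$ and $\re\xi\ge0$,
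\[
D(\xi)=D_0(\zeta)+o(1),\qquad D_0(\zeta)=1-\frac12\int_0^1\frac{p^2|\varphi'(p)|}{\zeta-p}\dd p .
\]
The function $D_0$ is continuous on $\{\im\zeta\ge0\}$ and tends to $1$ at infinity. Its imaginary part is nonzero if $\im\zeta>0$ or $0<\zeta<1$. It is at least $1$ for $\zeta\le0$, and it is positive for $\zeta\ge1$ by \eqref{edge}. Hence \eqref{pen} holds for small $d$.

By \cite[Theorem 1.2]{FRS}, there exist smooth states satisfying \eqref{pen} that are compactly supported in the eye and constant near the center. Mollify such a profile $G$ with a compactly supported Gevrey kernel, and multiply by a constant to restore the magnetization. This changes $K$ by an arbitrarily small amount in $L^1$, so it preserves \eqref{pen}. We obtain states as in Theorem \ref{flat}. \qed

\section{The perturbed pendulum in complex time}\label{S7}

In this section $T$ is large, $f^0=\eta+r$, and $r,m$ satisfy the assumptions of Proposition \ref{nonlin}. At level $T$ we write $m$ for $m_T$.

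We call a quantity \emph{negligible} if it is $O(T^Ce^{-T^6})$. The notation $A\preceq B$ means $|A|\le CT^{C'\sigma}B$, where $C'$ does not depend on $\sigma$. Since $\sigma$ is chosen last, such factors are absorbed by any gain $T^{-\mu/2}$. We will use the scales
\[
t_0=T^{1-4\sigma},\qquad u_1=T^{-1+6\sigma},\qquad u_2=T^{-1+7\sigma}.
\]

\subsection{Holomorphic data}

Let $\phi$ be even and supported in $\{a\le a_1\}$, with $\|\phi\|_{\gamma,\rho}\le1$. Its Fourier transform in $z$ is $O(e^{-\delta_0|\xi|^{1/\gamma}})$. Let $\phi_T$ be obtained by restricting this transform to $|\xi|\le T^8$. It is entire, even and real, and it is a function of $a$ if $\phi$ is.

On this ball, $T^{-\sigma}|\xi|\le|\xi|^{1-\sigma/8}$, and $1-\sigma/8<1/\gamma$. Hence every derivative of $\phi_T$ is bounded, uniformly in $T$, on $\{|\im z|\le4T^{-\sigma}\}$. There, $\phi_{2T}-\phi_T=O(e^{-T^7})$.

On real points we also have $\phi_T-\phi=O(e^{-T^7})$. By the two constants theorem, $\phi_T$ is therefore negligible where $|\im z|\le2T^{-\sigma}$ and $a(\re z)\ge(a_1+a_2)/2$.

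For $|\im\theta|\le1$, the derivatives in $(\theta,a)$ are bounded as well. This follows from the identity $p^{-1}F'(p)=\int_0^1F''(\tau p)\dd\tau$ for even $F$. To construct $K_T$, we use the approximation $\{\eta_T,c\}$, which has the same properties.

For real $s\le T$, let $g(s)=f_T^0\circ\Phi_s$. Consider the set
\[
\cD_s=\{|\im z|\le T^{-2\sigma},\ \ |\im a|\le\delta_0/\jb s,\ \ a(\re z)\le a_2+\delta_0\}.
\]
Since $\im a=\re z\cdot\im z$, it contains the segment from each of its points $z$ to $\re z$. The map $\Phi_s$ is real, so by Lemma \ref{real} it sends $\cD_s$ into $\{|\im z|\le T^{-\sigma}\}$. Thus $g(s)$ is holomorphic on $\cD_s$ and negligible near $a=a_2$. It satisfies
\begin{equation}\label{gb}
\begin{gathered}
|g-g(0)|\le C|z|^2,\qquad |g-\eta_T|+|\nabla_z(g-\eta_T)|\preceq\eps,\\
|D^j_{\theta,a}g|\le C_j\jb s^{j-1+\sigma}\quad(j\ge1,\ |\im\theta|\le\delta_0).
\end{gathered}
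\end{equation}
Here and below, $g(0)$ means the value at the center $z=0$.

\subsection{A complex cycle}

For $t\in\Omega_T$, put $\alpha=\arg(1+t)$ and $\varrho(u)=(1-u/u_1)_+$. Let $\Sigma_t$ be the surface parametrized by $\re\theta\in\T$ and $u\in[0,a_2]$ through
\[
\omega(a)=\omega(u)e^{-i(1-\varrho(u))\alpha},\qquad \im\theta=-\varrho(u)\frac{1-\mu}{2\kappa}\im t .
\]
For real $t$ it is the real disc $\{a\le a_2\}$. We integrate over it against $\mathrm d\theta\wedge\mathrm da/2\pi$.

Set $Y=(1-\mu)y/\kappa$, so that $y\le Y\le2y$ and $e^Y\le CT^{1-\mu}$. On $\Sigma_t$ we have
\[
|a-u|\le CT^{-\sigma}u,\qquad |\im a|\le C|\alpha|,\qquad |\im z|\le T^{-\mu/3}.
\]
Let $t_*=\min(\frac12\re t,T^{1-6\sigma})$. We call $s_0$ \emph{admissible} if $t_*/2\le s_0\le\frac12\re t$ and $s_0|\alpha|\le CT^{-\sigma}$. In that case $\Sigma_t\subset\cD_{s_0}$.

By symmetry, we assume $\im t\le0$ in the estimates. For $s$ on the segment $[s_0,t]$ we have $\alpha\re s=\im s+O(T^{-\sigma})$. The free angle $\vartheta=\theta+\omega s$ therefore satisfies
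\begin{equation}\label{ang}
2\im\vartheta=\varrho(u)(Y-2y_s)+O(T^{-\sigma}).
\end{equation}
Let $Z(s,s_0)$ denote the flow of $H-mc$ along this segment.

\begin{lemma}\label{late}
The trajectories issued from $\psi_{s_0}(\Sigma_t)$ exist along $[s_0,t]$. They stay in a fixed compact subset of the domain of holomorphy of $c$ and $H$. If $\re t\ge2T^{1-6\sigma}$ and $u\le2u_2$, then $\log a$ and the angle differ from their free values by $\preceq\eps T^{-2+2\kappa}$.
\end{lemma}

\begin{proof}
If $\re t\le2T^{1-6\sigma}$, then $y\le2T^{-\sigma}$ and $|m(s)|\le C\eps\jb s^{-3}$. The trajectories stay within $O(\eps)$ of the free ones.

Otherwise, $|s|\ge T^{1-6\sigma}/2$ on the segment. For $u\ge u_1$, the free trajectory stays in $\cU$ by \eqref{ang}. In the variables of Lemma \ref{nf}, the action moves by $\preceq\eps T^{-1-\mu}$, and the angle deviates by $\preceq\eps T^{-\mu}$.

Now let $u\le2u_2$. We denote the true angle by $\vartheta$, and assume as a bootstrap hypothesis that both deviations are at most $1$. Then
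\[
|a|\preceq T^{-1},\qquad X:=e^{2|\im\vartheta|}\le Ce^{|2y_s-Y|}\le CT^{1-\mu},
\]
so $z$ is small. The equations are
\[
\frac{\mathrm d}{\mathrm ds}\log a=m\,a^{-1}\partial_\theta c,\qquad \dot\vartheta=\omega(a)-m\,\partial_ac .
\]
Both $a^{-1}\partial_\theta c$ and $\partial_ac$ are linear combinations of $1$ and $e^{\pm2i\vartheta}$, up to $O(|a|X^2)$. Using $y\le\kappa\log(1+T)$ and $4\kappa+2\mu<3$, we find
\begin{gather*}
(w+|e_-|)X\preceq T^{-3-\mu}e^{y/\kappa+2y-Y}+T^{-3}e^Y\preceq T^{-3+2\kappa},\\
|e_+|(1+|e^{-2i\vartheta}|)\preceq T^{-3}e^{2y}\preceq T^{-3+2\kappa},\\
|e_+|\,|a|X^2\preceq T^{-4}(e^{6y-2Y}+e^{2Y})\preceq T^{-3+2\kappa}.
\end{gather*}
The time integrals of these terms are $\preceq T^{-2+2\kappa}$.

The remaining term is $e_+e^{2i\vartheta}$, whose size is $\preceq T^{-3}e^{4y-Y}\preceq T^{-4+4\kappa+\mu}\le T^{-1}$. It follows that $\dot\vartheta-1\preceq T^{-1}$, so the logarithmic derivative of this term differs from $4i$ by $\preceq T^{-1}$. Its time integral is therefore $\preceq T^{-4+4\kappa+\mu}\le T^{-2+2\kappa}$.

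This bounds the deviation of $\log a$. Since $T|a|\preceq1$, the same bound follows for the angle, and the bootstrap closes.
\end{proof}

\subsection{Holomorphic extension of the magnetization}

For admissible $s$, put $U(s)=c\circ Z(t,s)\circ\psi_s$, and define
\[
I_T(t)=\int_{\Sigma_t}g(t_*)\,U(t_*).
\]
The integrand is holomorphic. By Stokes' formula, a deformation of the cycle changes the integral only by boundary terms. They vanish at $a=0$, and they are negligible at $u=a_2$.

Similarly, $\partial_s(gU)=m\{gU,c\circ\psi_s\}$ gives an exact form, and $c$ is constant on $\{a=0\}$. Hence $t_*$ may be replaced by any admissible time, up to a negligible error.

\begin{lemma}\label{ext}
There is a family $(\cM_T)$ with limit $\cM[f^0,m]$ such that $\cM_T-I_T$ is negligible. Up to a negligible term, $|\cM_{2T}-\cM_T|\le C\eps T^{-1}\mathcal E_T$.
\end{lemma}

\begin{proof}
If the cycle and the time $t_*$ are frozen, the integral is locally holomorphic in $t$. Both depend on $t$ in a Lipschitz way, with constants polynomial in $T$. By the preceding remarks, $\bar\partial I_T$ is therefore negligible. We subtract its Cauchy transform over $\Omega_T$ to obtain $\cM_T$.

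To compare two levels, we first deform the cycle and the starting time of level $T$ into those of level $2T$. We then replace $f^0_T$ by $f^0_{2T}$. These errors are negligible.

It remains to change $m$ by $\Delta m=m_{2T}-m_T$. On $[0,t_*]$ we use variation of constants and Lemma \ref{real}. On $[t_*,t]$ we use Gronwall's lemma in the coordinates $z$. The resulting change is at most
\[
CT^{1+\sigma}\int_0^{t_*}|\Delta m|\dd s+C\int_{t_*}^te^{C|t-s|}|\Delta m|\,|\mathrm ds|\le C\eps T^{-1}\mathcal E_T(t).
\]
For real $t$, the convergence $I_T(t)\to\cM[f^0,m](t)$ is immediate.
\end{proof}

Let $V=\operatorname{span}(1,e_+,e_-)$ and $B_T=\Omega_T\cap\{\re t>T/4\}$. On $B_T$, the sector condition in the definition of $\Omega_T$ is inactive. The next lemma reduces our task to estimates modulo $V$ on these blocks.

\begin{lemma}\label{glue}
Let $N$ be a family with $[N]\le\eps'$. Assume that $|N_{T_1}|\le\eps'w$ on $\Omega_{T_1}$. Assume also that for each $T>T_1$ there is $v_T\in V$ with $|N_T-v_T|\le\eps'w$ on $B_T$. Then $N=q+Q$ with $|q|+\|Q\|\le C\eps'$. The same holds with $\jb t^{-\mu}w$ in place of $w$, in the assumptions and in the bound for $Q^\sharp$.
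\end{lemma}

\begin{proof}
Put $v_{T_1}=0$. On $B_T\cap B_{2T}$ we have $|v_{2T}-v_T|\le C\eps'w$. Evaluating on the real axis, we see that the coefficient of $1$ changes by $O(\eps'T^{-3-\mu})$. Evaluating near the upper and lower boundaries, we then see that the coefficients of $e_\pm$ change by $O(\eps'T^{1-2\kappa-\mu})$. Hence $v_T$ converges to some $v\in V$, and $|v-v_T|\le C\eps'w$ on $\Omega_T$.

For $t\in\Omega_T$, let $T'\ge T_1$ be the first level with $\re t<T'$. The point $t$ belongs to the domains of all the levels between $T'$ and $T$. Therefore $|N_T-N_{T'}|(t)\le C\eps'e^{-T'^5/2}$, and the estimate at level $T'$ concludes the proof.
\end{proof}

\subsection{The free flow}

\begin{lemma}\label{freeblock}
Let $t\in B_T$. Let $g$ be even, holomorphic and bounded on $\cD_{t_0}$, and $O(T^{-\infty})$ near $a=a_2$. Assume that $g$ is the sum of a function of $a$ and a function $g^1\preceq\eps$, and that $\nabla_zg^1\preceq\eps$ where $|a|\le\delta_0/t_0$. Then $\int_{\Sigma_t}g\;c\circ\psi_t$ differs from an element of $V$ by $\preceq\eps T^{-3\mu}w+O(T^{-\infty})$.
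\end{lemma}

\begin{proof}
The integral equals $\sum_\ell\int g_{-\ell}C_\ell e^{i\ell\omega t}\dd a$. The term $\ell=0$ is constant up to $O(T^{-\infty})$.

For $\ell\ne0$, we deform the contour in the $\omega$-plane. It first follows $\omega=1+i\tau\operatorname{sgn}\ell$ for $0\le\tau\le\tau_0$, where $\tau_0$ is a small multiple of $1/t_0$. It then runs horizontally, and finally returns to the old endpoint. The last two pieces contribute $O(T^{-\infty})$ in total.

On the first piece, $|a|\simeq\tau$ and $|e^{i\ell\omega t}|\le e^{|\ell|(y-\tau T/4)}$. Cauchy's estimate in $\theta$, with $|z|\simeq T^{-2\sigma}$, gives
\[
g_{-\ell}C_\ell\preceq\eps(CT^{2\sigma}\tau)^{|\ell|}.
\]
The terms with $|\ell|\ge4$ thus sum to $\preceq\eps T^{-5}e^{4y}$.

For $|\ell|=2$, write $g_2e^{2i\theta}=\zeta_+^2A(\zeta_+\zeta_-)$, where $\zeta_\pm=\sqrt a\,e^{\pm i\theta}$. The third Fourier mode of $\partial_{\zeta_-}g^1$ is $\zeta_+^3A'(a)$. Taking $|\zeta_+|\simeq T^{-2\sigma}$ gives $A'\preceq\eps$, and likewise for $g_{-2}$. The amplitude is therefore a multiple of $\tau^2$, up to $\preceq\eps\tau^3$. This yields a multiple of $e_\pm(t)$, with an error $\preceq\eps T^{-4}e^{2y}$. We conclude by \eqref{wts}.
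\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
By linearity, assume $\|\phi\|_{\gamma,\rho}=1$. Apply Lemma \ref{ext} with $m=0$, and Lemma \ref{freeblock} with $g=\phi_T$ and $\eps=1$. Then apply Lemma \ref{glue} with the weight $\jb t^{-\mu}w$, starting from a fixed large level. The limit at infinity of $\cM[\phi,0]$ is $\fc(\phi)$, by the Riemann--Lebesgue lemma. Note that the differences between consecutive levels are negligible for these families.
\end{proof}

\subsection{The echo estimate}

Let $\Gamma_\alpha$ be the cylinder on which $\theta$ and $\nu=e^{i\alpha}\omega(a)$ are real. We only consider angles $|\alpha|\le CT^{-1}\log T$. Let $\cW$ be the algebra of restrictions, to a given interval, of functions of $\nu$ with integrable Fourier transform. We recall that
\begin{equation}\label{wi}
\|A\|_\cW\le C\|A\|_{L^2}^{1/2}\|A\|_{H^1}^{1/2}.
\end{equation}

\begin{lemma}\label{zero}
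On $\Gamma_\alpha\cap\{0\le\re a\le a_2\}$, we have $\|\partial_a(g_0(t_0)-\eta_T)\|_\cW\le C\eps$.
\end{lemma}

\begin{proof}
The bound is clear at time $0$. Averaging $\partial_sg=m\{g,c\circ\psi_s\}$ in $\theta$ gives
\[
\partial_s\partial_ag_0=-m(s)\sum_\ell i\ell\,\partial_a^2\big(g_{-\ell}C_\ell e^{i\ell\omega s}\big).
\]
For $s\le t_0$ we have $|\im(e^{-i\alpha}s)|\le T^{-\sigma}$, and $C_\ell$ decays exponentially in $\ell$. By \eqref{gb} and \eqref{wi}, the sum has $\cW$ norm $O(\jb s^{2+\sigma})$. This is integrable against $m^\sharp$, because $\sigma<\mu$.

For $m^\flat$, we integrate $e^{i(\ell\omega\pm2)s}$ by parts in $s$. As in Lemma \ref{nf}, the functions $C_\ell/(\ell\omega\pm2)$ are holomorphic. The boundary terms are $O(\eps)$. If the derivative falls on $(1+s)^{-3}$, the integrand is $O(\eps\jb s^{-2+\sigma})$. The same holds if it falls on $g_{-\ell}$, since $D^j\partial_sg=O(\jb s^{j-2+\sigma})$ for $j\le3$.
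\end{proof}

\begin{proposition}\label{block}
On $B_T$, the function $\cM_T-K*m$ differs from an element of $V$ by at most $C\eps(\eps+T^{-\mu/2})w+O(T^{-\infty})$.
\end{proposition}

\begin{proof}
Throughout the proof, identities hold up to $O(T^{-\infty})$. For $t\in B_T$, the time $t_0$ is admissible. Thus $\cM_T=\int_{\Sigma_t}gU$, with $g=g(t_0)$ and $U=U(t_0)$. Set
\[
\chi(a)=\frac1{\sqrt\pi}\int_{(a-u_2)/u_1}^{\infty}e^{-p^2}\dd p,\qquad g^e=\chi\,(g-g(0)),\qquad g^b=g-g^e .
\]
For $|\im a|\le u_1$, the entire function $\chi$ is bounded. Up to $O(T^{-\infty})$, it equals $1$ for $\re a\le\frac34u_2$ and $0$ for $\re a\ge2u_2$.

\medskip\noindent\emph{Step 1: the center.}
On the part $u\le2u_2$ of $\Sigma_t$, the estimates \eqref{gb} and \eqref{ang} and Lemma \ref{late} give
\[
g^e\preceq T^{-1}e^{\varrho Y},\qquad U-c\circ\psi_t\preceq T^{-1}e^{\varrho(2y-Y)}\,\eps T^{-2+2\kappa}.
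\]
This part has area $\preceq T^{-1}$. Replacing $U$ by $c\circ\psi_t$ therefore costs
\[
\preceq\eps T^{-5+2\kappa}e^{2y}\le C\eps T^{-3\mu}w .
\]
By Lemma \ref{freeblock}, $\int_{\Sigma_t}g^eU$ lies in $V$ up to $\preceq\eps T^{-3\mu}w$.

\medskip\noindent\emph{Step 2: the size of the nonlinear correction.}
Let $\tilde Z$ be the flow of $H+P$ from Lemma \ref{nf}. Let $s\in\Omega_T$ satisfy $\re s\ge t_0$, and assume that $\alpha=\arg(t-s)$ is $O(T^{-1}\log T)$. Along $[s,t]$, the free flow acts on $\Gamma_\alpha$ as the real shear $\theta\mapsto\theta+\nu\tau$. Moreover,
\[
p:=\sup_{[s,t]}\|P\|_\cU\le T^{-2-\mu/2},
\]
so $\tilde Z(t,s)$ is defined near $\Gamma_\alpha$. For $\phi$ holomorphic on $\cU$, put
\[
\Lambda_{s,t}(F,\phi)=\int_{\Gamma_\alpha}F\;\phi\circ\tilde Z(t,s),\qquad \Lambda^0_{s,t}(F,\phi)=\int_{\Gamma_\alpha}F\;\phi\circ\psi_{t-s}.
\]
Our functions $F$ will be holomorphic near the part $u_2/2\le\re a\le a_2$ of the cylinder, and $O(T^{-\infty})$ near both ends of this part. We cut them off smoothly there, at scale $u_2$ at the inner end and at a fixed scale at the outer end. By Stokes' formula we may freeze $\alpha$ locally, and we obtain
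\begin{equation}\label{der}
\partial_s\Lambda_{s,t}(F,\phi)=\Lambda_{s,t}(\{F,H+P(s)\},\phi),\qquad \partial_t\Lambda_{s,t}(F,\phi)=\Lambda_{s,t}(F,\{\phi,H+P(t)\}).
\end{equation}
Fix an integer $n_0\ge1+2/\mu$. With $\hat F$ the Fourier transform in $(\theta,\nu)$, let
\[
|F|_*=\sum_k\int(1+|k|+|\xi|/T)^{n_0}|\hat F(k,\xi)|\dd\xi .
\]
We claim that
\begin{equation}\label{key}
|\Lambda_{s,t}(F,\phi)-\Lambda_{s,t}^0(F,\phi)|\le C\,Tp\,|F|_*\|\phi\|_\cU .
\end{equation}

It suffices to treat $\|\phi\|_\cU=1$ and $F=\varphi(\nu)e^{i(k\theta+\xi\nu)}$, where $\varphi$ is a fixed cutoff with support in $\cU$. Put $\Theta=1+|k|+|\xi|/T$. We iterate Duhamel's formula $n_0$ times along $[s,t]$. This takes place on the fixed real manifold $\Gamma_\alpha$, where the first identity in \eqref{der} is exact for smooth compactly supported $F$. Each bracket with $P$ costs at most $C\Theta Tp$, and each time integration costs $CT$. Since $|\phi\circ\tilde Z|\le1$, the remainder is at most
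\[
C\Theta^{n_0}(T^2p)^{n_0}\le C\Theta^{n_0}Tp .
\]
In the term of order $1\le n<n_0$, expand the $n$ factors $P$ in modes $j_1,\dots,j_n$, and expand $\phi$ in modes $\ell$. We obtain time integrals of
\[
\int B(\nu)\,e^{i\nu(\xi+\sum j_i\tau_i+\ell|t-s|)}\dd\nu,\qquad \|B\|_{C^2}\le C(\Theta Tp)^ne^{-\delta_0(|\ell|+\sum|j_i|)},
\]
where $B$ is compactly supported and $0\le\tau_i\le2T$. Suppose first that some $j_i$ is nonzero. Two integrations by parts in $\nu$ make the integral in $\tau_i$ converge, and the total is at most $C\Theta^nT^{-1}(T^2p)^n$. If all the $j_i$ vanish, each bracket has the form $\partial_aP_0\,\partial_\theta$ and costs only $C\Theta p$. The total is then at most $C\Theta^n(Tp)^n$. Summing over the modes proves \eqref{key}.

\medskip\noindent\emph{Step 3: decomposition of $g^b$.}
Let
\[
\Xi=\psi_{-t_0}\circ\Psi_{t_0}\circ\psi_{t_0},\qquad \tilde g=g^b\circ\Xi,\qquad \tilde c_t=c\circ\Psi_t .
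\]
We work in the region $\re a\ge u_2/4$, $|\im a|\le\delta_0/t_0$, $|\im\theta|\le\delta_0T^{-2\sigma}$. There $\Xi-\mathrm{id}\preceq T^{-2}$. By \eqref{gb} we have $D_{\theta,a}g^b\preceq1$, since the factor $\chi'$ is compensated by $g-g(0)=O(|a|)$. Thus $\tilde g-g^b\preceq T^{-2}$. By Cauchy's estimates, \eqref{wi} and Lemma \ref{zero},
\begin{equation}\label{gt}
\begin{gathered}
\|\tilde g_k\|_{C^1}\preceq1,\qquad \|\partial_a(\tilde g_0-g_0^b)\|_\cW\preceq T^{-1/2},\qquad \|\tilde g_0'\|_\cW\preceq1,\\
\text{where}\quad \partial_ag_0^b=(1-\chi)g_0'-\chi'\,(g_0-g(0)).
\end{gathered}
\end{equation}
The functions $\tilde g_k$ for $k\ne0$, and $\tilde g_0'$, are $O(T^{-\infty})$ near both ends. Each of their derivatives costs at most $Ct_0$. Their Fourier transforms in $\nu$ are therefore $O(T^{-\infty})$, and rapidly decreasing, for $|\xi|\ge T^{1-\sigma}$. The modes $|k|>T^{3\sigma}$ of $\tilde g$ sum to $O(T^{-\infty})$ for real $\theta$.

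Set $F_k(s)=\tilde g_k(a)e^{ik(\theta-\omega s)}$. Since $Z(t,s)=\Psi_t\circ\tilde Z(t,s)\circ\Psi_s^{-1}$, we obtain
\[
\int_{\Sigma_t}g^bU=J(t_0)+\sum_{0<|k|\le T^{3\sigma}}\Lambda_{t_0,t}(F_k(t_0),\tilde c_t),\qquad J(s)=\int_{\psi_s\Sigma_t}(\tilde g_0\circ\Psi_s^{-1})\;c\circ Z(t,s).
\]
In $J$, the first factor is defined to be the constant $g(0)$ on the part $u\le u_2/2$. Near the junction, the two definitions agree up to $O(T^{-\infty})$.

\medskip\noindent\emph{Step 4: the modes $k\ne0$.}
This is where the echoes are controlled. Let $\bar w=\sup_{B_T}w$, so that $w(t)\simeq\bar w\,T^{-1}e^{y/\kappa}$ on $B_T$. We first prove that, for all $t\in B_T$,
\begin{equation}\label{gain}
\Lambda_{t_0,t}(F_k(t_0),\phi)\preceq\eps T^{-3\mu}\bar w\,\|\phi\|_\cU .
\end{equation}
Let $\|\phi\|_\cU=1$. Let $s$ run over the vertical segment from $t_0$ to $s_1=t_0-i\kappa\operatorname{sgn}(k)\log t_0$, which lies in $\Omega_T$. By \eqref{der},
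\[
\Lambda_{t_0,t}(F_k(t_0),\phi)=\Lambda_{s_1,t}(F_k(s_1),\phi)-\int_{t_0}^{s_1}\Lambda_{s,t}(\{F_k(s),P(s)\},\phi)\dd s .
\]
On the corresponding cylinders, $k\im(\omega s)=-|k|\nu y_s+O(1)$. We also have $|k|\ge2$, $\nu\ge\omega_*$ and $2\omega_*>1/\kappa$. Hence \eqref{gt} gives
\[
|F_k(s)|_*\preceq e^{-2\omega_*y_s},\qquad |\{F_k(s),P(s)\}|_*\preceq\eps Tw(s)e^{-2\omega_*y_s}\preceq\eps\bar w .
\]
The Fourier transforms of these two functions are concentrated in $|\xi|\le CT^{1-\sigma}$, while $|t-s|\ge T/8$. So the nonzero modes of $\phi$ contribute $O(T^{-\infty})$ to $\Lambda^0$. The zero mode of $\phi$ contributes nothing for $F_k$. For the bracket, it contributes
\[
\int F_k\{P,\phi_0\}\preceq\eps T^{-1}\bar w .
\]
Finally, $p\preceq\eps\bar w$. By \eqref{key}, the corrections to $\Lambda^0$ are
\[
\preceq\eps T^{1-2\omega_*\kappa}\bar w\quad\text{at }s_1,\qquad\qquad \preceq\eps^2T\bar w^2\quad\text{in the integral}.
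\]
Since $2\omega_*\kappa-1>3\mu$ and $\bar w\le CT^{-2}$, this proves \eqref{gain}.

We next improve \eqref{gain} away from the boundary of $B_T$. Write $\Lambda_t(\phi)$ for its left side, and split
\[
\tilde c_t=c_++c_-+C_0+(\tilde c_t-c),\qquad c_\pm=\sum_{\pm\ell>0}C_\ell e^{i\ell\theta}.
\]
By \eqref{gain}, the last term contributes $\preceq\eps T^{-3}e^{2y}\bar w\le CT^{-1}\eps w$.

For $C_0$, we have $\partial_t\Lambda_t(C_0)=\Lambda_t(\{C_0,P(t)\})\preceq\eps w\bar w$. Integrating along the real axis and then vertically, we see that $\Lambda_t(C_0)$ is constant up to $\preceq\eps T^{-1}w$.

For $c_+$, we move the final time down to the boundary of $B_T$, a distance $d_0\ge\kappa\log(T/4)-y$. By \eqref{der},
\[
\Lambda_t(c_+)=\Lambda_{t-id_0}(c_+\circ\psi_{id_0})+i\int_0^{d_0}\Lambda_{t-id}\big(\{c_+\circ\psi_{id},P(t-id)\}\big)\dd d .
\]
Here $\|c_+\circ\psi_{id}\|_\cU\le Ce^{-2\omega_*d}\le Ce^{-d/\kappa}$ and $w(t-id)\le Ce^{d/\kappa}w(t)$. By \eqref{gain}, both terms are $\preceq\eps T^{-3\mu}w(t)$. For $c_-$ we move upwards instead.

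There are $\preceq1$ values of $k$. The nonzero modes thus contribute a constant, up to $\preceq\eps T^{-3\mu}w$.

\medskip\noindent\emph{Step 5: the mode $k=0$.}
Stokes' formula gives $J'(s)=\Lambda_{s,t}(\{\tilde g_0,P(s)\},\tilde c_t)$ on $[t_0,t]$. With $\mathcal G$ as in Lemma \ref{nf}, expanding the flow $\Psi_t$ yields
\[
J(t)=\int\tilde g_0C_0\dd a-\int\{\tilde g_0,\mathcal G(t)\}\,c+\text{an error}\preceq\eps^2T^{-6}e^{4y}.
\]
The first two terms belong to $V$.

On $[t_0,t]$ we have $p\preceq\eps w(t)$, and $|\{\tilde g_0,P\}|_*\preceq p$ by \eqref{gt}. By \eqref{key}, replacing $\Lambda$ by $\Lambda^0$ in $\int J'$ costs $\preceq T^2p^2\preceq\eps^2T^{-\mu}w$.

For any $P_1(s)$ and $\phi$ holomorphic on $\cU$, a Fourier expansion bounds $|\Lambda^0_{s,t}(\{\tilde g_0,P_1(s)\},\phi)|$ by
\[
C\|P_1(s)\|_\cU\|\phi\|_\cU\sum_{\ell\ne0}e^{-\delta_0|\ell|}\big(|\widehat{\tilde g_0'}|*\jb\cdot^{-2}\big)(\ell|t-s|).
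\]
The sum has an integral in $s$ that is $\preceq1$. We may therefore replace $P$ by $-m^\sharp c$, and $\tilde c_t$ by $c$, at the cost $\preceq\eps T^{-\mu}w$. Modulo $V$ and this error,
\[
J(t_0)=\int_{t_0}^tK^b(t-s)m^\sharp(s)\dd s,\qquad K^b(s)=\sum_\ell i\ell\int\tilde g_0'\,C_\ell^2e^{i\ell\omega s}\dd a .
\]
Deform the path into $[t_0,t/2]\cup[t/2,t]$. On the first piece, $K^b(t-s)=O(T^{-\infty})$, by the localization in $\xi$ from Step 3. We are left with $\int_0^{t/2}K^b(s)m^\sharp(t-s)\dd s$.

It remains to compare $K^b$ and $K_T$ in $L^1$ along $[0,t/2]$. No power of $T$ may be lost in the main term here. In the definition of $K_T$, split $\eta_T'=\chi\eta_T'+(1-\chi)\eta_T'$. The first part involves $\int\chi\{\eta_T,c\}(c\circ\psi_s-1)$. It is $\preceq T^{-3}e^{2y}$ as in Step 1, so its $L^1$ norm is $\preceq T^{-2+2\kappa}$.

The $L^1$ norm of the remaining difference is bounded by
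\[
C\sum_{\ell\ne0}\big\|C_\ell^2\big(\tilde g_0'-(1-\chi)\eta_T'\big)\big\|_\cW,
\]
where the norm is taken on the whole line, after the cutoff at the ends. Since $C_\ell^2=O(a^2)$, the product of $C_\ell^2(1-\chi)$ with this cutoff has $C^1$ norm $O(e^{-\delta_0|\ell|})$. The term $C_\ell^2\chi'(g_0-g(0))$ has $C^1$ norm $\preceq T^{-1}e^{-\delta_0|\ell|}$. Lemma \ref{zero} and \eqref{gt} therefore give
\[
\int_0^{t/2}|K^b-K_T|\,|\mathrm ds|\le C(\eps+T^{-1/4}).
\]
On this segment $w(t-s)\le Cw(t)$. Hence $J(t_0)-K\star m^\sharp$ lies in $V$ up to $C\eps(\eps+T^{-\mu/2})w$. By Lemma \ref{conv}, $K*m-K\star m^\sharp$ lies in $V$ up to $C\eps T^{-\mu}w$. This completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{nonlin}}

Consider the family
\[
N_T=\cM_T-1-\fc(r)-(\cS r)_T-K_T*m_T .
\]
We first give a crude bound on all of $\Omega_T$. For $s$ on the path $[0,t_*]\cup[t_*,t]$, the function $c\circ\psi_s$ is holomorphic and bounded on a $T^{-3}$-neighborhood of $\Sigma_t$ in the coordinates $z$. Moreover $|m|\le C\eps$. So there is an absolute constant $C_1$ such that, if $\eps T^{C_1}\le1$, a Taylor expansion of the flows gives
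\[
I_T=\int_{\Sigma_t}f_T^0\;c\circ\psi_t+\int_0^tm(s)\int_{\Sigma_t}\{\eta_T,c\circ\psi_s\}\,c\circ\psi_t\dd s+O(\eps^2T^{C_1}),
\]
up to a negligible term. We have used Stokes' formula on the second piece of the path. The path may now be moved to the segment $[0,t]$. By Fourier expansion, the inner integral is then $K_T(t-s)$, up to a negligible term. Thus $N_T=O(\eps^2T^{C_1})$, up to a negligible term.

Choose a power of two $T_1\simeq\eps^{-1/(2C_1+8)}$. Then $|N_{T_1}|\le C\eps^{3/2}w$ on $\Omega_{T_1}$. For $T\ge T_1$, the $O(T^{-\infty})$ errors are $O(\eps^2w)$, and the negligible errors are $O(\eps^2\mathcal E_T)$.

By Lemma \ref{ext} and the bound $|K_T*(m_{2T}-m_T)|\le C\eps T^{-3}\mathcal E_T$, we have $[N]\le C\eps(\eps+T_1^{-1})$. By Propositions \ref{free} and \ref{block}, $N_T$ lies in $V$ on $B_T$ up to $C\eps(\eps+T_1^{-\mu/2})w$. Lemma \ref{glue} then applies with $\eps'=C\eps^{1+\delta}$, for some $\delta>0$. \qed

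\subsection{Proof of Theorem \ref{flat}}

We run the same proof without the terms that come from the center. Choose $a_1<a_2$ as before, and any $0<\omega_*<\omega(a_2)$. Take
\[
\kappa=\frac3{4\omega_*},\qquad \mu=\frac1{40},\qquad w=\jb t^{-N-\mu}e^{y/\kappa}.
\]
Define $\cX$ with $m^\flat=0$, and let $V$ be the space of constants. The first inequality of \eqref{wts} still holds. Lemma \ref{nf} is replaced by $\Psi_t=\mathrm{id}$ and $P=-mc$.

All the data, including the rescaled ones, are constant on $\{a\le3a_-\}$ for some $a_->0$. By the two constants theorem, $g(s)-f^0(0)$ is negligible near $a=a_-$. We restrict $\Sigma_t$ to $a_-\le u\le a_2$, where $\varrho=0$. Only the cases of Lemma \ref{late} in which the trajectory stays in $\cU$ are then needed, and they require no upper bound on $\kappa$.

To account for the missing disc, we add to $I_T$ the term
\[
\frac{f^0(0)}{2\pi}\oint\Big(\int_0^ac(\theta,a')\dd a'\Big)\dd\theta,
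\]
taken over the image of the inner boundary circle under $Z(t,t_*)\circ\psi_{t_*}$. We add the analogous term to $J$. For real $t$, Stokes' formula shows that this is the contribution of the disc. In every deformation, its variation cancels the inner boundary term up to a negligible error. Its variation with $m$ is bounded by the displacement of the curve. Hence Lemma \ref{ext} holds.

In Lemma \ref{freeblock}, the nonzero modes are now negligible at both ends, so there is no contribution from $a=0$. Consequently $K_T$ and $(\cS\phi)_T$ decay faster than any power of $t$ on $\Omega_T$, and so does $K*m-K\star m$. This replaces Proposition \ref{free} and Lemma \ref{conv}. Proposition \ref{inv} follows from the first part of its proof, with $W=w$.

In Proposition \ref{block} we take $\chi=0$. Step 1 disappears, $\tilde g=g$, $\tilde c_t=c$, and both cutoffs are at a fixed scale. Steps 2 to 5 then use only Lemma \ref{zero} and the relations
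\[
\bar w\le CT^{-2-\mu},\qquad w\simeq\bar w\,T^{-1}e^{y/\kappa},\qquad 2\omega_*\kappa-1>3\mu,
\]
which all still hold. The parameter $\sigma$, and hence $\gamma_0$, now depends on $N$.

Finally, we take $T_1\simeq\eps^{-1/(2C_1+2N+2)}$. The fixed point argument of Section \ref{S3} gives $M(t)=\lambda^2(1+m(\lambda t))$ with $|m|\le C\eps\jb t^{-N-\mu}$. \qed

\begin{thebibliography}{99}

\bibitem{AC} J. Aguilar, J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).

\bibitem{BOY} J. Barr\'e, A. Olivetti, Y. Y. Yamaguchi, \emph{Algebraic damping in the one-dimensional Vlasov equation}, arXiv:1104.1890.

\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, arXiv:1311.2870.

\bibitem{BGHP} D. Bian, E. Grenier, W. Huang, B. Pausader, \emph{Stability and instability of small inhomogeneous steady states of the Vlasov--HMF model}, arXiv:2612.06658.

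\bibitem{CL} S. Chaturvedi, J. Luk, \emph{Linear and nonlinear phase mixing for the gravitational Vlasov--Poisson system under an external Kepler potential}, preprint (2024).

\bibitem{FHR} E. Faou, R. Horsin, F. Rousset, \emph{On linear damping around inhomogeneous stationary states of the Vlasov-HMF model}, arXiv:2105.02484.

\bibitem{FR} E. Faou, F. Rousset, \emph{Landau damping in Sobolev spaces for the Vlasov-HMF model}, arXiv:1403.1668.

\bibitem{FRS} E. Faou, F. Rousset, T. Seetohul, \emph{Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model}, arXiv:2609.16998.

\bibitem{GNR} E. Grenier, T. T. Nguyen, I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, arXiv:2004.05979.

\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.

\bibitem{HRSS} M. Had\v zi\'c, G. Rein, M. Schrecker, C. Straub, \emph{Damping versus oscillations for a gravitational Vlasov-Poisson system}, arXiv:2301.07662.

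\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).

\bibitem{SM} C. L. Siegel, J. K. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.

\bibitem{Z} E. Zehnder, \emph{Generalized implicit function theorems with applications to some small divisor problems, I}, Comm. Pure Appl. Math. 28 (1975).

\end{thebibliography}

\end{document}
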